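\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Large box limit for 2D NLS in the full range]{The large box limit of the 2D cubic nonlinear Schr\"odinger equation in the full range of parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Faou, Germain and Hani proved that the cubic Schr\"odinger equation on a periodic square of side $L$, with data of size $\epsilon$, is approximated by the continuous resonant (CR) equation if $\epsilon<L^{-1-\gamma}$. Buckmaster, Germain, Hani and Shatah relaxed this to $\epsilon<L^{-\gamma}$ for smoother data. We remove every relation between $\epsilon$ and $L$. For the original class of data, and in the original norm, the error is $O(\epsilon^2+1/\log L)$, and this is sharp. When $\epsilon$ does not tend to zero, the solution first scatters as it would on $\R^2$, and then follows (CR) starting from the scattering state. This holds for defocusing data of any size and for focusing data below the ground state, and it extends to profiles that are only in $L^2$.
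\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A wave packet in a large periodic box disperses at first as it would in the plane. Later it wraps around the box and refocuses many times, and the small nonlinear effects of these returns accumulate. The continuous resonant equation describes the result. So far it has been derived only for data whose size tends to zero like a power of the size of the box. The purpose of this paper is to determine the large box limit without that restriction.

\subsection{Presentation of the equation}
We consider
\begin{equation}\label{NLS}\tag{NLS}
-i\partial_tu+\Delta u=\lambda|u|^2u,\qquad x\in\T^2_L=\R^2/L\Z^2,\qquad\lambda=\pm\epsilon^2,
\end{equation}
where $+$ is the defocusing sign. Put $e(x)=e^{2\pi ix}$ and $\Z^2_L=L^{-1}\Z^2$, and define the \emph{profile} $a$ of $u$ by
\[
u(t,x)=L^{-2}\sum_{K\in\Z^2_L}a(t,K)\,e^{4\pi^2i|K|^2t}e(K\cdot x).
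\]
In the variables $s=4\pi t$ and $\kappa=\lambda/4\pi$, which are used in all the proofs, the equation reads
\begin{equation}\label{profile}
\begin{gathered}
\partial_sa=i\kappa N_s(a,a,a),\\
N_s(f,g,h)(K)=L^{-4}\sum_{\eta,\zeta\in\Z_L^2}f(K+\eta)\bar g(K+\eta+\zeta)h(K+\zeta)\,e(-s\eta\cdot\zeta).
\end{gathered}
\end{equation}
Keeping only the terms with $\eta\cdot\zeta=0$ gives an operator $N^{\rm res}$ and the \emph{resonant system} $\partial_sa=i\kappa N^{\rm res}(a,a,a)$. Its continuous counterpart is
\begin{equation}\label{CR}\tag{CR}
\begin{gathered}
-i\partial_\tau g=\pm\tfrac12\cE(g,g,g),\\
\cE(f,g,h)(\xi)=\int_{\R^2}\int_\R f(\xi+r\zeta^\perp)\bar g(\xi+r\zeta^\perp+\zeta)h(\xi+\zeta)\,dr\,d\zeta .
\end{gathered}
\end{equation}
Here $\frac12\cE(g,g,g)$ is the nonlinearity $\mathcal T(g,g,g)$ of \cite[Section 6]{FGH}. The operator $\cE$ is bounded on $L^2(\R^2)$. Equation \eqref{CR} is globally well-posed in $L^2$ and propagates Sobolev norms and weighted $L^2$ norms \cite[Theorem 2.8]{FGH}. One unit of time for \eqref{CR} corresponds to the time
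\[
T^*=\frac{\pi^2L^2}{12\,\epsilon^2\log L}
\]
for \eqref{NLS}.

\subsection{The weakly nonlinear large-box limit}
Let $X^\sigma$ be the space with norm $\sup\jb\xi^\sigma|g(\xi)|$, and let $\sigma>2$. Faou, Germain and Hani \cite[Theorem 2.4]{FGH} considered data $a(0)=g_0$ with $g_0,\nabla g_0\in X^{\sigma+1}$. They proved that $a(t)-g(t/T^*)=O((\log L)^{\gamma-1})$ in $X^\sigma$, provided that $\epsilon\ll L^{-1-\gamma}$. They left open what happens for $L^{-1}<\epsilon<L^{-1/2}$ \cite[Remark 2.5]{FGH}.

The best range known to us is due to Buckmaster, Germain, Hani and Shatah \cite{BGHS}, who also treat other dimensions and nonlinearities. Using normal forms of arbitrarily high order, they obtain the error $O(1/\log L+\epsilon^2L^\gamma)$ for every $\gamma>0$, for data with nine derivatives in $X^{\sigma+4}$, $\sigma>4$. For smoother data they also add a term of size $1/\log L$ to \eqref{CR}, which reduces the error to $O(L^{-1/3+\gamma}+\epsilon^2L^\gamma)$. Both results require $\epsilon$ to be smaller than a negative power of $L$.

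For data whose mass does not tend to zero, the closest result is that of Herr and Kwak \cite[Theorem 1.5]{HK2}. They take a Gaussian of small fixed mass, with frequencies in a sparse sublattice of $\Z^2$, and show that the solution on $\T^2$ is asymptotically a linear solution times a phase. That phase rotation is the evolution of a Gaussian under \eqref{CR}. In a different direction, Faou and Mouzard \cite{FM} relate resonant operators to scattering for small, truncated periodic data on $\R^2$.

We show that the approximation of \cite{FGH} holds whenever $\epsilon\to0$ and $L\to\infty$, with the optimal error (Theorem \ref{thmA}). We also identify the limit when $\epsilon$ stays of order one (Theorems \ref{thmB} and \ref{thmC}).

\subsection{Organization of the paper}
Section \ref{results} contains the statements. Section \ref{bounds} proves bounds on $N_s$ that are uniform in $L$, and Section \ref{conv} computes its time integrals. The approximation theorems are proved in Section \ref{approx}, and their sharpness in Section \ref{sharp}.

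\subsection{Notations}
Throughout, $L\ge3$ and $\sigma>2$. Implicit constants may depend on $\sigma$, but not on $L$ or $\epsilon$. Trilinear operators are antilinear in the second argument, and $T(f)$ stands for $T(f,f,f)$. We set
\[
\ell=L^2/\log L,\qquad \nu(I)=1+|I|/\ell\quad\text{for an interval }I .
\]
Thus $t/T^*$ is a constant multiple of $\epsilon^2s/\ell$.

\subsubsection{Function spaces}
On $\Z^2_L$, let $\|f\|_2^2=L^{-2}\sum|f(K)|^2$ and $\|f\|_{X^\sigma_L}=\sup\jb K^\sigma|f(K)|$. Let $\mathsf S_if(K)=f(K+\mathbf e_i/L)$ and $D_i=L(\mathsf S_i-1)$ for $i=1,2$, and put
\[
\|f\|_Z=\|f\|_2+\sum_i\|D_if\|_2,\qquad \|f\|_Y=\|f\|_Z+\|f\|_\infty .
\]
We call $f$ \emph{local} if it is supported in a ball of radius one. Fix a smooth partition of unity $\chi_j=\chi(\cdot-j)\ge0$, $j\in\Z^2$, with $\chi$ supported in $B(0,1)$. Define
\[
\|f\|_{Z^\sigma_L}=\sup_j\jb j^\sigma\|\chi_jf\|_Z,\qquad \|f\|_{Y^\sigma_L}=\sup_j\jb j^\sigma\|\chi_jf\|_Y .
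\]
All our trilinear operators produce functions supported in $\operatorname{supp}f-\operatorname{supp}g+\operatorname{supp}h$. Estimates for local functions therefore imply weighted estimates, by means of
\begin{equation}\label{sum}
\sum_{|j_1-j_2+j_3-j|\le4}\jb{j_1}^{-\sigma}\jb{j_2}^{-\sigma}\jb{j_3}^{-\sigma}\lesssim\jb j^{-\sigma}.
\end{equation}
For continuous functions on $\R^2$, we define $Z$, $Y$ and $Y^\sigma$ in the same way, with integrals and derivatives in place of sums and differences. We also set
\[
\|g\|_{W^\sigma}=\|g\|_{X^\sigma}+\|\nabla g\|_{X^\sigma}.
\]
This norm controls both $Y^\sigma$ and the $Y^\sigma_L$ norm of the restriction of $g$ to $\Z^2_L$. For a function of time with values in a space $\mathcal B$, we write $\|f\|_{V(\mathcal B)}=\sup\|f\|_{\mathcal B}+\int\|\partial_sf\|_{\mathcal B}\,ds$. Time integrals are taken pointwise in frequency.

\subsubsection{The linear flow}
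We write $U_sf(x)=L^{-2}\sum_Kf(K)e(K\cdot x+s|K|^2/2)$. Then
\[
u=U_sa,\qquad\|U_sf\|_{L^2(\T^2_L)}=\|f\|_2,\qquad U_sN_s(f,g,h)=U_sf\,\overline{U_sg}\,U_sh .
\]
By \eqref{sum}, $N_s$ is bounded on $X^\sigma_L$, uniformly in $s$ and $L$. Hence \eqref{profile} is locally well-posed in $X^\sigma_L$, and a solution continues as long as this norm stays bounded.

\section{Statement of the results}\label{results}

\subsection{Formal derivation of the limit}
This subsection is heuristic and is not used in the proofs. It refines the picture in \cite[Section 2.4]{FGH}, where the scattering operator of $\R^2$ acts once per period.

Near the time $s=L^2p/q$, with $p,q$ coprime and $q\ll L$, the linear flow focuses the solution into $q^2$ copies of its profile, each of amplitude $1/q$. Each copy scatters, and the profile $g$ changes by about $i\kappa q^{-2}\cE(g)$. The sum of $q^{-2}$ over $0<p/q\le\theta$ and $q\le L$ is about $6\pi^{-2}\theta\log(L\min(\theta,1))$. This gives \eqref{CR} on the time scale $T^*$.

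Only the strength $\epsilon^2/q^2$ of each single event has to be small. If $\epsilon\sim1$, the time $T^*$ corresponds to $\theta\sim1/\log L$, so every fraction in $(0,\theta]$ has $q\gtrsim\log L$. The only strong event is then the one at $s=0$, which replaces the data by their scattering state.

\subsection{Uniform bounds and approximation theorems}
\subsubsection{Uniform bounds on the nonlinearity}
The first result bounds the whole nonlinearity at each fixed time. It takes the place of the iterated normal forms.

\begin{theorem}\label{thmN}
There is a function $\rho=\rho_L\ge0$ such that $\int_I\rho\lesssim\nu(I)$ for every interval $I$, and
\[
\|N_s(f,g,h)\|_{Y^\sigma_L}\lesssim\rho(s)\,\|f\|_{Y^\sigma_L}\|g\|_{Y^\sigma_L}\|h\|_{Y^\sigma_L}\qquad\text{for all }s\in\R .
\]
\end{theorem}

\subsubsection{Discrete to continuous convergence}
Let $E_s$ be the operator on $\R^2$ obtained from $N_s$ by replacing $L^{-4}\sum_{\eta,\zeta}$ with $\iint d\eta\,d\zeta$. Then $\cE=\int_\R E_s\,ds$. Indeed, this is Fourier inversion for Schwartz functions, and both sides are bounded on $L^2$. Put
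\[
c(s)=\frac{6s}{\pi^2L^2}\log_+\min\Big(\frac s{4\pi L},L\Big).
\]

\begin{theorem}\label{thmD}
Let $S=\theta L^2>0$.

\textup{(i)} If $f,g,h$ have norm at most one in $W^{\sigma+1}$, then
\[
\Big\|\int_0^SN_s(f,g,h)\,ds-\frac{6S}{\pi^2\ell}\,\cE(f,g,h)\Big\|_{X^\sigma_L}\lesssim1+\theta .
\]

\textup{(ii)} Uniformly for $f,g,h$ in a bounded subset of the Schwartz space,
\[
\Big\|\int_0^S(N_s-E_s)(f,g,h)\,ds-c(S)\,\cE(f,g,h)\Big\|_{Y^\sigma_L}\lesssim\theta+L^{-1/2}.
\]
\end{theorem}

\subsubsection{Approximation theorems}
The data and the norm in the next theorem are those of \cite[Theorem 2.4]{FGH}.

\begin{theorem}\label{thmA}
There are $C,c_0>0$, depending only on $\sigma$, with the following property. Let $g$ solve \eqref{CR} on $[0,M]$ with $0<B=\sup_{[0,M]}\|g\|_{W^{\sigma+1}}<\infty$, and suppose that
\[
\delta:=\epsilon^2B^2+\frac1{\log L}\le c_0 .
\]
Then the solution of \eqref{profile} with $a(0,K)=g(0,K)$ satisfies
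\[
\|a(t)-g(t/T^*)\|_{X^\sigma_L}\le CB\,\delta\,e^{CB^2t/T^*}\qquad\text{for }\ 0\le t\le T^*\min\Big(M,\frac{c_0}{B^2}\log\frac1\delta\Big).
\]
\end{theorem}

If $\epsilon^2B^2\le1/\log L$, this gives the bound $B(\log L)^{\gamma-1}$ of \cite{FGH} up to times of order $\gamma B^{-2}T^*\log\log L$. Neither term of $\delta$ can be improved. Write $\operatorname{Err}(g_0,L)$ for $\sup_{t\le T^*}\|a(t)-g(t/T^*)\|_{X^\sigma_L}$ when the data are $g_0$.

\begin{proposition}\label{propS}
Let $g_0(\xi)=e^{-|\xi|^2/2}$ and $\tilde g_0(\xi)=2g_0(2\xi)$. For all small $\epsilon$ and all large $L$,
\[
\operatorname{Err}(g_0,L)+\operatorname{Err}(\tilde g_0,2L)\gtrsim\epsilon^2+1/\log L .
\]
\end{proposition}

The term $1/\log L$ comes entirely from the resonant system.

\begin{corollary}\label{corR}
In Theorem \ref{thmA}, let $a^{\rm res}$ solve the resonant system with the same data. If $\delta$ is small in terms of $B$ and $M$, then
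\[
\sup_{t\le MT^*}\|a(t)-a^{\rm res}(t)\|_{X^\sigma_L}\lesssim_{B,M}\epsilon^2 .
\]
Consequently, the error $L^{-1/3+\gamma}+\epsilon^2L^\gamma$ in \cite[Theorem 2]{BGHS} can be replaced by $L^{-1/3+\gamma}+\epsilon^2$, for all small $\epsilon$ and all large $L$.
\end{corollary}

We now drop the assumption that $\epsilon$ is small. Given $g_0\in L^2(\R^2)$, let
\[
u^\infty(t,x)=\int_{\R^2}v(t,\xi)e^{4\pi^2i|\xi|^2t}e(x\cdot\xi)\,d\xi,\qquad v(0)=g_0,
\]
solve \eqref{NLS} on $\R^2$, so that $\partial_sv=i\kappa E_s(v)$. Call a bounded set $\cI\subset\R\setminus\{0\}$ \emph{admissible} for $g_0$ if $u^\infty$ is bounded in $L^4([0,\infty)\times\R^2)$ uniformly in $\lambda\in\cI$. By Dodson's theorems \cite{D1,D2} and the small data theory, the set
\begin{equation}\label{adm}
\cI=[-\lambda_-,\lambda_+]\setminus\{0\},\qquad 0\le\lambda_+<\infty,\qquad 0\le\lambda_-\|g_0\|_{L^2}^2<\|Q\|_{L^2}^2,
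\end{equation}
is admissible, where $Q$ is the ground state of $\Delta Q-Q+Q^3=0$.

For $\lambda$ in an admissible set, $v(t)$ converges in $L^2$ as $t\to\infty$ to the \emph{scattering state} $g_+$. Let $G$ solve \eqref{CR} with $G(0)=g_+$, and define
\begin{equation}\label{defb}
b(t)=\begin{cases}v(t),&0\le t\le L,\\ G(\tau(t)),&t>L,\end{cases}\qquad
\tau(t)=2|\kappa|c(s)=\frac t{T^*}\cdot\frac{\log_+\min(t/L,L)}{\log L}.
\end{equation}

\begin{theorem}\label{thmB}
Let $g_0\in W^{\sigma+1}$, let $\cI$ be admissible for $g_0$, and let $M>0$. For large $L$ and all $\lambda\in\cI$, the solution of \eqref{profile} with $a(0,K)=g_0(K)$ exists on $[0,MT^*]$, and
\[
\sup_{\lambda\in\cI}\ \sup_{0\le t\le MT^*}\|a(t)-b(t)\|_{X^\sigma_L}\longrightarrow0\qquad\text{as }L\to\infty .
\]
If $g_0$ is a Schwartz function, the left-hand side is $O(1/\log L)$.
\end{theorem}

In the critical norm, the profile needs neither smoothness nor decay. Let $\Pi_Lg(K)$ be the average of $g$ over $K+[0,1/L)^2$, so that $\|\Pi_Lg\|_2\le\|g\|_{L^2}$.

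\begin{theorem}\label{thmC}
Let $g_0\in L^2(\R^2)$, let $\cI$ be as in \eqref{adm}, and let $M>0$ and $A\ge1$. Take data such that $\|a(0)-\Pi_Lg_0\|_2\to0$ as $L\to\infty$ and $\|\jb Ka(0)\|_2\le L^A$. Then
\[
\sup_{\lambda\in\cI}\ \sup_{0\le t\le MT^*}\|a(t)-\Pi_Lb(t)\|_2\longrightarrow0\qquad\text{as }L\to\infty .
\]
\end{theorem}

\begin{remark}
(a) For $t\le MT^*$ and bounded $\epsilon$, we have $\tau(t)=t/T^*+O(\log\log L/\log L)$. In the convergence statements, $G(\tau(t))$ may therefore be replaced by $G(t/T^*)$.

(b) Taking $L=N$ and $\epsilon=N^{-r}$ and rescaling gives data of size one in $H^r(\T^2)$ at frequency $N$. The range $r>1$ was reached in \cite[Theorem 2.6]{FGH}, and $r>0$ in \cite{BGHS}. Theorems \ref{thmB} and \ref{thmC} reach the critical exponent $r=0$.

(c) We prove a rate in Theorem \ref{thmB} only for Schwartz data. We do not know whether the time $T^*\log(1/\delta)$ in Theorem \ref{thmA} is optimal.
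\end{remark}

\section{Proof of Theorem \ref{thmN}: uniform bounds on $N_s$}\label{bounds}

\subsection{A counting estimate}
Let $|x|_L=\operatorname{dist}(x,L\Z^2)$ and $\jb x_L=(1+|x|_L^2)^{1/2}$. Define
\[
\rho(s)=L^{-2}\sum_{\zeta\in\Z^2_L,\ |\zeta|\le4}\jb{s\zeta}_L^{-2}.
\]
By the triangle inequality,
\begin{equation}\label{near}
|y|_L\le|x|_L\quad\Longrightarrow\quad\jb x_L^{-2}\le4\jb{x-y}_L^{-2}.
\end{equation}

\begin{lemma}\label{lemrho}
For every interval $I$, $\int_I\rho\lesssim\nu(I)$.
\end{lemma}

\begin{proof}
For each $\zeta$, apply \eqref{near} with $y=s_0\zeta$, where $s_0$ minimizes $|s\zeta|_L$ on $\bar I$. This gives $\int_I\rho\le8\int_0^{|I|}\rho$. After subdividing $I$, it is thus enough to show that for $0<\theta\le1$,
\[
\int_0^{\theta L^2}\rho=\sum_{n\in\Z^2,\ |n|\le4L}\int_0^\theta\frac{dr}{1+L^2\operatorname{dist}(rn,\Z^2)^2}\lesssim1+\theta\log L .
\]
The term $n=0$ equals $\theta$. Let $n\ne0$. A point $m\in\Z^2$ nearest to $rn$ satisfies $|m|\le2\theta|n|$ and $|m\cdot n^\perp|\le|n|$. Each such pair $(m,n)$ contributes at most
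\[
\int_\R\frac{dr}{1+L^2|rn-m|^2}=\frac\pi{L|n|}\Big(1+\frac{L^2|m\cdot n^\perp|^2}{|n|^2}\Big)^{-1/2}\lesssim\frac1{L|n|(1+|m\cdot n^\perp|)}.
\]
The pairs with $m=0$ give $O(1)$ in total.

Fix $m\ne0$ and put $d=\gcd(m)$. Then $m\cdot n^\perp=dk$ with $|k|\le4L$. For each $k$, the points $n$ form a progression of step $|m|/d\le2|n|$, and $|m|/2\theta\le|n|\le4L$. Summing over dyadic values of $|n|$, we find $\sum_n|n|^{-1}\lesssim\frac d{|m|}\log\frac{16\theta L}{|m|}$. Also $\sum_k(1+d|k|)^{-1}\lesssim1+d^{-1}\log L$. The pairs with $m\neq0$ therefore give at most a constant times
\[
\frac1L\sum_{0<|m|\le8\theta L}\frac{\gcd(m)+\log L}{|m|}\log\frac{16\theta L}{|m|}.
\]
Since $\sum_{0<|m|\le X}\gcd(m)\lesssim\sum_{d\le X}d(X/d)^2\lesssim X^2\log(2X)$, a dyadic summation in $|m|$ bounds this by $O(\theta\log L)$.
\end{proof}

\subsection{Estimates at a fixed time}
The operators $D_i$ are lattice versions of the Galilean vector fields, which give decay on $\R^2$. The next lemma shows that they give the decay $\rho^{1/2}$ on the torus. Put
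\[
\mathcal B_s(f,g)=\|U_sf\,U_sg\|_{L^2}+\sum_i\big(\|U_sD_if\,U_s\mathsf S_ig\|_{L^2}+\|U_sf\,U_sD_ig\|_{L^2}\big).
\]

\begin{lemma}\label{lemfixed}
For local functions,
\begin{align}
\|U_sf\|_\infty^2&\lesssim\rho(s)^{1/2}\mathcal B_s(f,f),\label{GN}\\
\|U_sf\|_\infty&\lesssim\rho(s)^{1/2}\|f\|_Z,\label{decay}\\
\|N_s(f,g,h)\|_\infty&\lesssim\rho(s)\|f\|_Z\|g\|_Z\|h\|_\infty,\label{Ninf}\\
\|N_s(f_1,f_2,f_3)\|_Z&\lesssim\sum_k\|f_k\|_Z\prod_{l\ne k}\|U_sf_l\|_\infty.\label{NZ}
\end{align}
\end{lemma}

\begin{proof}
Let $A_{f,g}(\zeta)=L^{-2}\sum_Kf(K)\bar g(K+\zeta)e(-s\zeta\cdot K)$ and $\mathcal A(f,g)=L^{-2}\sum_\zeta|A_{f,g}(\zeta)|$. From the definitions,
\begin{align*}
U_sf\,\overline{U_sg}\,(x)&=L^{-2}\sum_\zeta A_{f,g}(\zeta)e(-\zeta\cdot x-s|\zeta|^2/2),\\
N_s(f,g,h)(K)&=L^{-2}\sum_\zeta A_{f,g}(\zeta)e(s\zeta\cdot K)h(K+\zeta).
\end{align*}
Hence
\[
\|A_{f,g}\|_2=\|U_sf\,U_sg\|_{L^2},\qquad\|U_sf\|_\infty^2\le\mathcal A(f,f),\qquad\|N_s(f,g,h)\|_\infty\le\mathcal A(f,g)\|h\|_\infty .
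\]
Shifting $K$ in the definition of $A_{f,g}$ gives
\[
L\big(e(s\zeta_i/L)-1\big)A_{f,g}=A_{D_if,\mathsf S_ig}+A_{f,D_ig}.
\]
Since $\sum_iL|e(x_i/L)-1|\gtrsim|x|_L$, it follows that $\|\jb{s\zeta}_LA_{f,g}\|_2\lesssim\mathcal B_s(f,g)$.

The function $A_{f,g}$ is supported in a ball of radius $2$. Apply \eqref{near} with the lattice point of that ball which minimizes $|s\zeta|_L$. It shows that $L^{-2}\sum\jb{s\zeta}_L^{-2}\le4\rho(s)$, the sum being over the ball. By the Cauchy--Schwarz inequality,
\begin{equation}\label{AB}
\mathcal A(f,g)\lesssim\rho(s)^{1/2}\mathcal B_s(f,g).
\end{equation}
This proves \eqref{GN}. As $|U_s\mathsf S_if|$ is a translate of $|U_sf|$, we have $\mathcal B_s(f,f)\lesssim\|U_sf\|_\infty\|f\|_Z$, and \eqref{decay} follows. Then $\mathcal B_s(f,g)\lesssim\rho^{1/2}\|f\|_Z\|g\|_Z$, so \eqref{AB} gives \eqref{Ninf}. Finally, \eqref{NZ} follows from H\"older's inequality on $\T^2_L$ and the Leibniz rule
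\[
D_iN_s(f,g,h)=N_s(D_if,\mathsf S_ig,\mathsf S_ih)+N_s(f,D_ig,\mathsf S_ih)+N_s(f,g,D_ih).\qedhere
\]
\end{proof}

Theorem \ref{thmN} follows from \eqref{decay}--\eqref{NZ}, \eqref{sum} and Lemma \ref{lemrho}.

\begin{remark}\label{remE}
The same proof works on $\R^2$, with $\partial_i$ in place of $D_i$ and the identity in place of $\mathsf S_i$. Thus Lemma \ref{lemfixed} and the trilinear bound in $Y^\sigma$ hold for $E_s$, with $\rho$ replaced by
\[
\rho_\infty(s)=\int_{|\zeta|\le4}\jb{s\zeta}^{-2}d\zeta\lesssim\jb s^{-2}\log(2+|s|).
\]
\end{remark}

\subsection{Two consequences of positivity}
Both lemmas below use the classical majorant argument: after averaging in time against a function with nonnegative Fourier transform, a multilinear sum has nonnegative coefficients. Herr and Kwak use the same device in \cite{HK1}.

\begin{lemma}\label{lemQ}
We have $N_s=Q_s+\partial_sP_s$, with trilinear operators satisfying
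\[
\|Q_s(f_1,f_2,f_3)\|_{X^\sigma_L}\lesssim\ell^{-1}\prod_k\|f_k\|_{X^\sigma_L},\qquad
\|P_s(f_1,f_2,f_3)\|_{Y^\sigma_L}\lesssim\prod_k\|f_k\|_{Y^\sigma_L}.
\]
The first bound also holds for $N^{\rm res}$.
\end{lemma}

\begin{proof}
Let $k(r)=\ell^{-1}e^{-\pi r^2/\ell^2}$, and set
\[
Q_s=\int k(r)N_{s-r}\,dr,\qquad P_s=\int k(r)\int_{s-r}^sN_{s'}\,ds'\,dr .
\]
By Theorem \ref{thmN}, the norm of $P_s$ is $\lesssim\int k(r)(1+|r|/\ell)\,dr\lesssim1$.

The operator $Q_s$ is obtained by inserting the factor $e^{-\pi\ell^2(\eta\cdot\zeta)^2}$ in \eqref{profile}. So if $|f_k|\le\omega:=\jb K^{-\sigma}$, both $|Q_s(f_1,f_2,f_3)|$ and $|N^{\rm res}(f_1,f_2,f_3)|$ are at most $Q_0(\omega)$. Since $\omega$ is bounded in $Y^\sigma_L$, Theorem \ref{thmN} gives $\|Q_0(\omega)\|_{X^\sigma_L}\lesssim\int k\rho\lesssim\ell^{-1}$.
\end{proof}

The bound on $N^{\rm res}$ is \cite[Theorem 2.2]{FGH}. The next lemma improves \eqref{decay}, on average in time, for functions that are small only in the supremum norm.

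\begin{lemma}\label{lemav}
Let $w(s)$, $s\in I$, be $C^1$ in time and supported in a fixed unit ball. Then
\[
\int_I\|U_sw(s)\|_\infty^2\,ds\lesssim\nu(I)\,\sup_I\|w\|_\infty^{1/2}\,\|w\|_{V(Y)}^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $I=[s_0,s_1]$. First let $f$ and $g$ be independent of time, with $g$ local. Expand $\int e^{-(s-s_0)^2/|I|^2}\|U_sf\,U_sg\|_{L^2}^2\,ds$ as a sum over four frequencies. It can only increase if we replace $(f,g,s_0)$ by $(|f|,\|g\|_\infty\omega,0)$, where $\omega$ is the sum of the boundedly many $\chi_j$ that meet the support of $g$. Applying \eqref{decay} to these $\chi_j$ and using Lemma \ref{lemrho}, we get
\begin{equation}\label{bil}
\int_I\|U_sf\,U_sg\|_{L^2}^2\,ds\lesssim\nu(I)\|f\|_2^2\|g\|_\infty^2 .
\end{equation}
Now let $f$ and $g$ depend on time. Differentiate $\int_r^{s_1}\|U_sf(r)\,U_sg(r)\|_{L^2}^2\,ds$ in $r$, and integrate over $r\in I$. By Cauchy--Schwarz and \eqref{bil},
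\begin{multline*}
\int_I\|U_rf(r)\,U_rg(r)\|_{L^2}^2\,dr\lesssim\nu(I)\|f(s_0)\|_2^2\|g(s_0)\|_\infty^2\\
+\nu(I)\int_I\|f\|_2\|g\|_\infty\big(\|f'\|_2\|g\|_\infty+\|f\|_2\|g'\|_\infty\big)\,dr .
\end{multline*}
Take $f\in\{w,D_iw\}$ and $g\in\{w,\mathsf S_iw\}$. This gives
\[
\int_I\mathcal B_s(w(s),w(s))^2\,ds\lesssim\nu(I)\sup_I\|w\|_\infty\|w\|_{V(Y)}^3 .
\]
Conclude with \eqref{GN}, Cauchy--Schwarz and Lemma \ref{lemrho}.
\end{proof}

\section{Proof of Theorem \ref{thmD}: convergence of the time integrals}\label{conv}

For a function $F(\eta,\zeta)$ on $\R^4$, put
\[
J[F]=\int_0^SL^{-4}\sum_{\eta,\zeta\in\Z^2_L}F(\eta,\zeta)e(-s\eta\cdot\zeta)\,ds,\qquad
\psi(\zeta)=\int_\R F(r\zeta^\perp,\zeta)\,dr,\qquad\cE[F]=\int_{\R^2}\psi .
\]
For $\Lambda\ge1$, call $F$ a \emph{$\Lambda$-bump} if it is supported in a product of two unit balls, $|F|+|\nabla F|\le1$, and $|\eta|,|\zeta|\le\Lambda$ on its support. A Schwartz function is a sum of such bumps with coefficients decaying rapidly in $\Lambda$. For $0\neq\zeta\in\Z^2_L$, write $d_\zeta=\gcd(L\zeta)$.

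\medskip\noindent\underline{Step 1: the main term.}
We claim that every $\Lambda$-bump satisfies
\begin{equation}\label{main}
L^{-2}\sum_{\zeta\ne0}\lfloor\theta d_\zeta\rfloor\,\psi(\zeta)=c(S)\cE[F]+O(\Lambda\theta).
\end{equation}
As in \cite{FGH}, the constant $6/\pi^2$ will come from M\"obius inversion.

In the integral defining $\psi$, the variable $r$ lies in an interval of length $2/|\zeta|$, and $|r|\le\Lambda/|\zeta|$. Hence $|\psi|\lesssim|\zeta|^{-1}\|F\|_\infty$ and $|\nabla\psi|\lesssim\Lambda|\zeta|^{-2}$. In particular,
\begin{equation}\label{Ebound}
|\cE[F]|\lesssim\|F\|_\infty .
\end{equation}
For $0<h\le1$, treating the region $|\zeta|\le4h$ separately, we get
\begin{equation}\label{riem}
\Big|h^2\sum_{\zeta\in h\Z^2\setminus\{0\}}\psi(\zeta)-\int\psi\Big|\lesssim\Lambda h\log\frac2h\lesssim\Lambda h^{1/2}.
\end{equation}
Let $\phi_q\le\theta q$ be the number of integers in $[1,\theta q]$ that are coprime to $q$. Then $\lfloor\theta d\rfloor=\sum_{q|d}\phi_q$, so the left side of \eqref{main} equals
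\[
\sum_{q\ge1}\phi_q\,L^{-2}\sum_{\zeta\in(q/L)\Z^2\setminus\{0\}}\psi(\zeta).
\]
For $q>L$, the inner sum has $O(1)$ terms, each $O(L/q)$, and it vanishes for $q>\Lambda L$. These $q$ contribute $O(\Lambda\theta)$. For $q\le L$, use \eqref{riem} with $h=q/L$. The errors add up to $O(\Lambda\theta\sum_{q\le L}q^{-1}(q/L)^{1/2})=O(\Lambda\theta)$. It remains to evaluate
\[
\sum_{q\le L}\frac{\phi_q}{q^2}=\sum_{k\le L}\frac{\mu(k)}{k^2}\sum_{q\le L/k}\frac{\lfloor\theta q\rfloor}{q^2}.
\]
In the inner sum the terms with $q<1/\theta$ vanish, and $\lfloor\theta q\rfloor=\theta q+O(1)$ in the others. It therefore equals $\theta\log_+(L\min(\theta,1))+O(\theta\log2k)$. Since $\sum_{k\le L}\mu(k)k^{-2}=6/\pi^2+O(1/L)$, the total is $c(S)+O(\theta)$. This proves \eqref{main}.

\medskip\noindent\underline{Step 2: Lipschitz functions.}
We claim that every $\Lambda$-bump satisfies
\begin{equation}\label{lip}
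J[F]=c(S)\cE[F]+O(\Lambda(1+\theta)).
\end{equation}
The terms with $\zeta=0$ contribute $O(\theta)$. Fix $\zeta=dn/L\ne0$, where $d=d_\zeta$ and $n$ is primitive. The function $\varphi(s)=L^{-2}\sum_\eta F(\eta,\zeta)e(-s\eta\cdot\zeta)$ has period $L^2/d$, and
\[
\int_0^{\beta L^2/d}\varphi=\sum_{j\in\Z}\gamma_j\int_0^\beta e(-jy)\,dy,\qquad\gamma_j=\frac1d\sum_{L\eta\cdot n=j}F(\eta,\zeta).
\]
Put $\Phi(r,z)=F(r\zeta^\perp+z\zeta/|\zeta|,\zeta)$ and $R=L|n|$. Choose $\alpha\in\R$ such that $n/|n|^2+\alpha n^\perp\in\Z^2$, which is possible because $n$ is primitive. Then
\[
\gamma_j=\frac1d\sum_{l\in\Z}\Phi\Big(\frac{j\alpha+l}d,\frac jR\Big),
\]
and this sum has $O(1+d/|\zeta|)$ nonzero terms.

The interval $[0,S]$ contains $\lfloor\theta d\rfloor$ full periods. Each contributes $\gamma_0=\psi(\zeta)+O(1/d)$, because $\Phi(\cdot,0)$ has total variation $O(1)$.

For the incomplete period we have $0\le\beta<1$. Write $\Phi(r,z)=\Phi(r,0)(1-|z|)_++\Phi_1(r,z)$. Then $|\Phi_1|\le2|z|$, and $\Phi_1(\cdot,j/R)\neq0$ for only $O(R)$ values of $j$. Since $|\int_0^\beta e(-jy)\,dy|\le1/|j|$, the contribution of $\Phi_1$ is $O(1+1/|\zeta|)$.

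To treat the other part, let $p(y)=d^{-1}\sum_l\Phi((y+l)/d,0)$. This function has period one, with $|p|\lesssim1+1/|\zeta|$ and $|p'|\lesssim\Lambda$. Hence $\sum_k|\hat p(k)|\lesssim\Lambda+1/|\zeta|$. The contribution in question is
\[
\sum_j\Big(1-\frac{|j|}R\Big)_+p(j\alpha)\int_0^\beta e(-jy)\,dy=\sum_k\hat p(k)\int_0^\beta\mathcal K(k\alpha-y)\,dy,
\]
where $\mathcal K(y)=\sum_j(1-|j|/R)_+e(jy)$. By Poisson summation $\mathcal K\ge0$, and its mean is one. So the last integral lies in $[0,1]$. Altogether,
\[
\int_0^S\varphi=\lfloor\theta d\rfloor\psi(\zeta)+O(\theta+\Lambda+1/|\zeta|).
\]
Summing over $\zeta$ and using \eqref{main} proves \eqref{lip}.

Now let $F(\eta,\zeta)=(\chi_{j_1}f)(K+\eta)\,\overline{(\chi_{j_2}g)}(K+\eta+\zeta)\,(\chi_{j_3}h)(K+\zeta)$. This is $O(\prod_k\jb{j_k}^{-\sigma-1})$ times a $\Lambda$-bump with $\Lambda=4\prod_k\jb{j_k}$. Also $c(S)=6S/(\pi^2\ell)+O(1+\theta)$. So \eqref{lip}, \eqref{Ebound} and \eqref{sum} prove part (i).

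\medskip\noindent\underline{Step 3: Schwartz functions.}
Let $F$ range over a bounded set of Schwartz functions. Let $\hat F(x,\zeta)=\int F(\eta,\zeta)e(-x\cdot\eta)\,d\eta$ and $\psi_S(\zeta)=\int_0^S\hat F(s\zeta,\zeta)\,ds$. We claim that
\begin{equation}\label{schw}
J[F]=\int\psi_S+c(S)\cE[F]+O(\theta+L^{-1/2}).
\end{equation}
We have $|\hat F|\lesssim\jb x^{-10}\jb\zeta^{-10}$, and $|\psi_S|+|\zeta||\nabla\psi_S|\lesssim|\zeta|^{-1}\jb\zeta^{-10}$ uniformly in $S$. For $\theta\ge1$, the claim follows from \eqref{lip}. Let $\theta<1$ and put $X=\theta L$. Poisson summation in $\eta$ gives
\[
J[F]=L^{-2}\sum_{m,n\in\Z^2}\int_0^S\hat F(s\zeta-Lm,\zeta)\,ds,\qquad\zeta=n/L .
\]
We split the pairs $(m,n)$ into four classes.

(a) $m=0$. The term $n=0$ is $O(\theta)$. The others sum to $\int\psi_S+O(L^{-1/2})$, as in \eqref{riem}.

(b) $|m|>2\theta|n|$. Here $|s\zeta-Lm|\ge L|m|/2$, so the total is $O(SL^{-10})=O(\theta)$.

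In the remaining two classes $0<|m|\le2\theta|n|$, so that $|\zeta|\ge|m|/2X$.

(c) $m\cdot n^\perp\ne0$. The line $s\mapsto s\zeta-Lm$ lies at distance $|m\cdot n^\perp|/|\zeta|$ from the origin. The integral is therefore $O(\jb\zeta^{-9}|m\cdot n^\perp|^{-2})$. For fixed $m$ and fixed $m\cdot n^\perp=k\gcd(m)$, the points $n$ form a progression of step $|m|/\gcd(m)$. Along it, $\sum\jb\zeta^{-9}\lesssim(1+L\gcd(m)/|m|)\jb{m/X}^{-7}$. Summing over $k\ne0$ and $m$, we bound this class by
\[
L^{-2}\sum_{m\ne0}\Big(1+\frac L{|m|}\Big)\jb{m/X}^{-7}\lesssim\frac{X^2+LX}{L^2}\lesssim\theta .
\]

(d) $m=rn$ with $r\in\R$. The integrand is $\hat F((s-rL^2)\zeta,\zeta)$, and its integral over $\R$ is $\psi(\zeta)$. Its integral over $[0,S]$ is thus
\[
\mathbf 1_{0<r\le\theta}\,\psi(\zeta)+O\Big(|\zeta|^{-1}\jb\zeta^{-10}\big(L^{-9}+\jb{X(n-m/\theta)}^{-9}\big)\Big).
\]
Summing first over $n$ and then over $m$, we bound the errors by
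\[
L^{-2}(1+X^{-2})\sum_{m\ne0}\frac X{|m|}\jb{m/X}^{-7}\lesssim L^{-2}X^2\le\theta .
\]
For given $n\neq0$, exactly $\lfloor\theta\gcd(n)\rfloor$ points $m$ have $0<r\le\theta$. So the main terms give the left side of \eqref{main}, and \eqref{schw} follows.

Finally, $F_\xi(\eta,\zeta)=f(\xi+\eta)\bar g(\xi+\eta+\zeta)h(\xi+\zeta)$ is a Schwartz function of $(\xi,\eta,\zeta)\in\R^6$. Apply \eqref{schw} to $\jb\xi^\sigma F_\xi$ and $\jb\xi^\sigma\nabla_\xi F_\xi$, for all $\xi\in\R^2$. This proves (ii) in $W^\sigma$, and hence in $Y^\sigma_L$.\qed

\section{Proof of the approximation theorems: convergence of (NLS) to (CR)}\label{approx}

If $T_s:\mathcal B^3\to\mathcal B'$ is a family of trilinear operators, integration by parts gives
\begin{equation}\label{ibp}
\Big\|\int_I(\partial_sT_s)(f(s))\,ds\Big\|_{\mathcal B'}\lesssim\sup_I\|T_s\|\ \|f\|_{V(\mathcal B)}^3 .
\end{equation}

\subsection{Proof of Theorem \ref{thmA}}
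Replacing $a$, $\epsilon$ and $g(\tau)$ by $a/B$, $\epsilon B$ and $g(\tau/B^2)/B$, we may assume that $B=1$. In this subsection $b(s)=g(t/T^*)$ and $w=a-b$, so that
\[
\partial_sb=\frac{6i\kappa}{\pi^2\ell}\cE(b).
\]
We work on $[0,S]$, where $\tau:=S/(4\pi T^*)\le\min(M,c_0\log(1/\delta))$. Then $\epsilon^2\nu([0,S])\lesssim1+\tau$. By \eqref{Ebound} and \eqref{sum}, $\cE$ is bounded on $X^{\sigma+1}$. It commutes with translations, so it is also bounded on $W^{\sigma+1}$. Hence $\|b\|_{V(W^{\sigma+1})}\lesssim1+\tau$.

Assume that on $[0,S]$,
\begin{equation}\label{boot}
\sup\|w\|_{X^\sigma_L}\le\delta^{1/2},\qquad\|w\|_{V(Y^\sigma_L)}\le\delta^{-1/6}.
\end{equation}
We will deduce that
\begin{equation}\label{improved}
\sup\|w\|_{X^\sigma_L}\lesssim\delta e^{C\tau},\qquad\|w\|_{V(Y^\sigma_L)}\lesssim e^{C\tau}.
\end{equation}
Since $e^{C\tau}\le\delta^{-Cc_0}$, this strictly improves \eqref{boot} if $c_0$ is small. Both norms are continuous in $S$ and vanish at $S=0$, so the theorem follows.

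\medskip\noindent\underline{Step 1: regularity of the profile.}
Let $m_j(s)=\|U_s\chi_ja(s)\|_\infty$. Apply \eqref{decay} to $\chi_jb$ and Lemma \ref{lemav} to $\chi_jw$. The powers of $\delta$ coming from \eqref{boot} cancel, and we obtain
\[
\int_Im_j^2\lesssim\jb j^{-2\sigma}\nu(I)\qquad\text{for every }I=[s_0,s_1]\subset[0,S].
\]
By \eqref{profile}, \eqref{NZ}, Cauchy--Schwarz in time and \eqref{sum},
\[
\sup_I\|a\|_{Z^\sigma_L}\le\|a(s_0)\|_{Z^\sigma_L}+C\epsilon^2\nu(I)\sup_I\|a\|_{Z^\sigma_L}.
\]
Since $\epsilon^2\le c_0$, we can split $[0,S]$ into $O(1+\tau)$ intervals with $C\epsilon^2\nu(I)\le\frac12$. The norm at most doubles on each of them, so $\|a\|_{Z^\sigma_L}\lesssim e^{C\tau}$. Also $\|a\|_{X^\sigma_L}\lesssim1$ by \eqref{boot}. Theorem \ref{thmN} now bounds $\int\|\partial_sa\|_{Y^\sigma_L}$, and with a larger $C$ we get
\begin{equation}\label{aV}
\|a\|_{V(Y^\sigma_L)}\lesssim e^{C\tau}.
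\end{equation}
This gives the second half of \eqref{improved}.

\medskip\noindent\underline{Step 2: the residual.}
Let $\mathcal R(s)=b(0)+i\kappa\int_0^sN_r(b)\,dr-b(s)$. Apply \eqref{ibp} to the operator in Theorem \ref{thmD}(i). Since $\epsilon^2S/L^2\lesssim\tau/\log L$, we find
\[
\|\mathcal R(s)\|_{X^\sigma_L}\lesssim\epsilon^2(1+S/L^2)(1+\tau)^3\lesssim\delta(1+\tau)^4 .
\]

\medskip\noindent\underline{Step 3: conclusion.}
By Lemma \ref{lemQ},
\[
w(s)=\mathcal R(s)+i\kappa\int_0^s\big[Q_r(a)-Q_r(b)\big]dr+i\kappa\int_0^s\big[(\partial_rP_r)(a)-(\partial_rP_r)(b)\big]dr .
\]
By \eqref{ibp} and \eqref{aV}, the last term is $O(\epsilon^2e^{C\tau})$ in $X^\sigma_L$. As $a$ and $b$ are bounded in $X^\sigma_L$,
\begin{equation}\label{gron}
\|w(s)\|_{X^\sigma_L}\lesssim\sup\|\mathcal R\|_{X^\sigma_L}+\epsilon^2e^{C\tau}+\frac{\epsilon^2}\ell\int_0^s\|w\|_{X^\sigma_L}\,dr .
\end{equation}
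Gronwall's lemma gives the first half of \eqref{improved}.\qed

\begin{proof}[Proof of Corollary \ref{corR}]
Constants may now depend on $B$ and $M$. The operator $N^{\rm res}$ is the mean of $N_s$ over $[0,L^2]$. Theorem \ref{thmD}(i) with $\theta=1$, Lemma \ref{lemQ} and Gronwall's lemma give $\|a^{\rm res}-b\|_{X^\sigma_L}\lesssim1/\log L$. So $a^{\rm res}$ is bounded in $X^\sigma_L$.

Since $\jb K\le\sum\jb{K_k}$ when $K=K_1-K_2+K_3$, a linear Gronwall inequality then bounds $a^{\rm res}$ in $X^{\sigma+1}_L$. By the Leibniz rule, another one bounds $D_ia^{\rm res}$ there. Hence the piecewise bilinear interpolant of $a^{\rm res}$ is bounded in $V(W^{\sigma+1})$.

The operator $\int_0^S(N_s-N^{\rm res})\,ds$ has period $L^2$ in $S$. By Theorem \ref{thmD}(i), it is therefore bounded from $(W^{\sigma+1})^3$ to $X^\sigma_L$, uniformly in $S$. By \eqref{ibp}, the residual of $a^{\rm res}$ is $O(\epsilon^2)$. Now \eqref{gron}, with $a^{\rm res}$ in place of $b$, proves the first assertion.

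For the second, note that $a^{\rm res}$, as a function of $t/T^*$, does not depend on $\epsilon$. Let $\epsilon\to0$ at fixed $L$, both in the first assertion and in \cite[Theorem 2]{BGHS}. This shows that $a^{\rm res}$ is within $O(L^{-1/3+\gamma})$ of the solution of the modified (CR) equation considered there. Conclude by the triangle inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
From now on $b$ is given by \eqref{defb}. All bounds are uniform in $\lambda\in\cI$.

\begin{lemma}\label{lemE}
Let $\sigma'>3$, let $g_0\in Y^{\sigma'}$, and let $\cI$ be admissible for $g_0$. Then, in the norm of $Y^{\sigma'}$,
\[
\sup_{s\ge0}\|v\|\lesssim1,\qquad\int_s^\infty\|\partial_sv\|\lesssim\jb s^{-1/2},\qquad\sup_{[0,M]}\big(\|G\|+\|\partial_\tau G\|\big)\lesssim1 .
\]
If $g_0$ is a Schwartz function, the same holds in every Schwartz seminorm.
\end{lemma}

\begin{proof}
Choose $2<\beta<\sigma'-1$, and then $\alpha>\frac12$ with $\beta(1-\alpha)>1$. Consider the norms
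\begin{gather*}
\|f\|_{(0)}=\|f\|_{H^1}+\|\jb\xi^\beta f\|_{L^2},\qquad\|f\|_{(1)}=\sum_j\|\chi_jf\|_Z,\\
\|f\|_{(2)}=\sum_j\|\chi_jf\|_Y,\qquad\|f\|_{(3)}=\|f\|_{Y^{\sigma'}} .
\end{gather*}
The norm $\|v\|_{(0)}$ is bounded by the usual persistence of regularity (see \cite[Chapter 3]{Tao}). Indeed, split $[0,\infty)$ into boundedly many intervals on which $u^\infty$ is small in $L^4$, and apply Strichartz estimates to $\jb\nabla^\beta u^\infty$ and $(x-2it\nabla)u^\infty$. The norm $\|G\|_{(0)}$ is then bounded on $[0,M]$ by \cite[Theorem 2.8]{FGH}.

Interpolate between $\|U_s\chi_jf\|_\infty\lesssim\|\chi_jf\|_{L^2}$ and \eqref{decay} on $\R^2$. Since $\beta(1-\alpha)>1$, Cauchy--Schwarz in $j$ gives
\[
\sum_j\|U_s\chi_jf\|_\infty\lesssim\rho_\infty^{\alpha/2}\sum_j\|\chi_jf\|_{L^2}^{1-\alpha}\|\chi_jf\|_Z^\alpha\lesssim\rho_\infty^{\alpha/2}\|f\|_{(0)}.
\]
It follows that
\[
\|E_s(f)\|_{(k)}\lesssim\rho_\infty(s)^\alpha\,\|f\|_{(k-1)}^2\|f\|_{(k)},\qquad k=1,2,3 .
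\]
For $k=1$ this uses \eqref{NZ}, and for $k=2$ it also uses \eqref{decay} and \eqref{Ninf}. For $k=3$, put the weight on the factor of largest frequency.

By Remark \ref{remE}, the equations for $v$ and $G$ are locally well-posed in $Y^{\sigma'}$. Since $\rho_\infty^\alpha\in L^1(\R)$ and $\cE=\int E_s\,ds$, Gronwall's lemma bounds the three norms in turn, first for $v$ and then for $G$. The bounds on the time derivatives follow from Remark \ref{remE}.

For Schwartz data we may take any $\sigma'$. Each derivative in $\xi$ solves a linear equation whose source is trilinear in lower derivatives. Induction and Gronwall's lemma bound it in $Y^{\sigma'}$.
\end{proof}

\noindent\underline{Step 1: stability.}
Let $I=[0,4\pi MT^*]$, so that $\epsilon^2\int_I\rho\lesssim1$. Suppose that $\|f(s)\|_{Y^\sigma_L}\le C_1$ on $I$, and put
\[
\mathcal R_f(s)=a(0)+i\kappa\int_0^sN_r(f)\,dr-f(s).
\]
Then $a-f=\mathcal R_f+i\kappa\int_0^s[N_r(a)-N_r(f)]\,dr$. Theorem \ref{thmN}, Gronwall's lemma and a continuity argument show that $a$ exists on $I$ and
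\begin{equation}\label{stab}
\sup_I\|a-f\|_{Y^\sigma_L}\le C_2\sup_I\|\mathcal R_f\|_{Y^\sigma_L},
\end{equation}
provided that the right side is at most one. Here $C_2$ depends only on $C_1$, $M$, $\cI$ and $\sigma$.

\medskip\noindent\underline{Step 2: Schwartz data.}
For $s\le4\pi L$ we have $c(s)=0$ and $\partial_sb=i\kappa E_s(b)$. For larger $s$ we have $\partial_sb=i\kappa c'(s)\cE(b)$. By Lemma \ref{lemE} and Remark \ref{remE}, both the jump of $b$ at $s=4\pi L$ and the integral of $E_s(b)$ after that time are $O(L^{-1/2})$ in $W^\sigma$. Therefore
\[
\mathcal R_b(s)=i\kappa\int_0^s\big(N_r-E_r-c'(r)\cE\big)(b(r))\,dr+O(L^{-1/2}).
\]
On each side of $4\pi L$, the function $b$ has bounded variation in every Schwartz seminorm. So Theorem \ref{thmD}(ii) and \eqref{ibp} give
\[
\sup_I\|\mathcal R_b\|_{Y^\sigma_L}\lesssim\epsilon^2|I|L^{-2}+L^{-1/2}\lesssim1/\log L .
\]
By \eqref{stab},
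\begin{equation}\label{smooth}
\sup_I\|a-b\|_{Y^\sigma_L}\lesssim1/\log L .
\end{equation}

\medskip\noindent\underline{Step 3: data in $W^{\sigma+1}$.}
Fix $\sigma'$ with $\max(\sigma,3)<\sigma'<\sigma+1$, and let
\[
\|f\|_*=\sup_j\jb j^{\sigma'}\|\nabla(\chi_jf)\|_{L^4(\R^2)}.
\]
This norm controls $Y^{\sigma'}$. It also controls $Y^\sigma_L$ uniformly in $L$, by Morrey's inequality $|D_if(K)|^4\lesssim L^2\int_{B(K,2/L)}|\nabla f|^4$. Truncating and mollifying $g_0$, we find $g_0^n\in C_c^\infty$ with $\|g_0^n-g_0\|_*\to0$.

Let $v^n$, $G^n$ and $b^n$ be built from $g_0^n$. By Lemma \ref{lemE}, Remark \ref{remE} and Gronwall's lemma, $v^n\to v$ and $G^n\to G$ in $Y^{\sigma'}$, uniformly in time. By \eqref{decay} on $\R^2$, the set $\cI$ is then admissible for $g_0^n$ when $n$ is large.

For fixed $n$, the values of $b^n$ lie in a bounded set of Schwartz functions. So their $Y^\sigma_L$ norms converge uniformly to their $Y^\sigma$ norms. Hence $\sup_I\|b^n\|_{Y^\sigma_L}\le C_1$ for $L\ge L_n$, with $C_1$ independent of $n$. By Step 2,
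\[
\sup_I\|\mathcal R_{b^n}\|_{Y^\sigma_L}\le C\|g_0-g_0^n\|_*+C_n/\log L .
\]
Now \eqref{stab} shows that $a$ exists on $I$ for large $L$, and that
\[
\limsup_{L\to\infty}\,\sup_I\|a-b^n\|_{X^\sigma_L}\lesssim\|g_0-g_0^n\|_* .
\]
Since $b^n\to b$ in $X^\sigma$, uniformly in time and in $L$, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thmC}}
We use the sharp Strichartz estimate of Herr and Kwak \cite[Theorem 1.2]{HK1}. It states that if $\phi$ has at most $n\ge3$ nonzero Fourier coefficients on $\T^2=(\R/2\pi\Z)^2$, then
\[
\|e^{it\Delta}\phi\|_{L^4([0,1/\log n]\times\T^2)}\lesssim\|\phi\|_{L^2}.
\]
Let $I=[0,4\pi MT^*]$, and let $P$ be the projection on the frequencies $|K|\le L^{2A+1}$. For $J\subset I$, put $\|u\|_J=\epsilon^{1/2}\|u\|_{L^4(J\times\T^2_L)}$. Rescaling, and summing over intervals of length comparable to $\ell$, we get
\begin{equation}\label{HK}
\|U_sPf\|_I\lesssim(\epsilon^2\nu(I))^{1/4}\|f\|_2\lesssim\|f\|_2 .
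\end{equation}

\medskip\noindent\underline{Step 1: high frequencies.}
For large $L$, the solution is global and $\|u\|_{H^1}\lesssim L^A$, by conservation of mass and energy. In the focusing case this uses, for small $\gamma>0$, the inequality
\[
\|u\|_{L^4}^4\le\big(2\|Q\|_{L^2}^{-2}+\gamma\big)\|u\|_{L^2}^2\|\nabla u\|_{L^2}^2+C_\gamma\|u\|_{L^2}^4\qquad\text{on }\T^2_L .
\]
To obtain it, multiply $u$ by a cutoff that is supported in a period cell and equals one on most of it. Then apply Weinstein's inequality \cite{W}, and average over translates of the cutoff.

Consequently $\|(1-P)u\|_{L^2}\lesssim L^{-A-1}$ and $\|(1-P)u\|_{L^4}^4\lesssim L^{-2}$ at each time. Since $\epsilon^2|I|\lesssim\ell$, we get $\|(1-P)u\|_I=o(1)$.

Let $\tilde u$ be another solution with the same $H^1$ bound. Apply \eqref{HK}, its dual and the Christ--Kiselev lemma \cite{CK} to $P(u-\tilde u)$. For $J=[s_0,s_1]\subset I$, this gives
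\begin{equation}\label{diff}
\sup_J\|u-\tilde u\|_{L^2}+\|u-\tilde u\|_J\lesssim\|(u-\tilde u)(s_0)\|_{L^2}+\big(\|u\|_J+\|\tilde u\|_J\big)^2\|u-\tilde u\|_J+o(1).
\end{equation}

\medskip\noindent\underline{Step 2: a smooth comparison solution.}
Take $\tilde g_0\in C_c^\infty$ with $\|g_0-\tilde g_0\|_{L^2}\le\eta$, where $\eta$ is small, and mark with a tilde everything built from it. By the $L^2$ stability of \eqref{NLS} on $\R^2$ and of \eqref{CR},
\[
\|\tilde u^\infty\|_{L^4([0,\infty)\times\R^2)}\le C,\qquad\sup_I\|b-\tilde b\|_{L^2}\le C\eta,\qquad\|\tilde G\|_{V(L^2)}\le C,
\]
where $C$ does not depend on $\eta$. We claim that
\begin{equation}\label{L4}
\limsup_{L\to\infty}\|\tilde u\|_I\le C,
\end{equation}
again with $C$ independent of $\eta$.

Let $f=\tilde G(\tau(t))$, which equals $\tilde g_+$ for $t\le L$. By \eqref{smooth} and Lemma \ref{lemE}, there is $s_0=s_0(\tilde g_0)$ such that $\|\tilde a-f\|_{Y^\sigma_L}\le1$ for $s\ge s_0$ and large $L$. By \eqref{decay}, $\|U_s(\tilde a-f)\|_{L^4}^4\lesssim\rho(s)$ for these $s$, and this contributes $O(1)$ to \eqref{L4}. Next, write $f(s)=f(0)+\int_0^sf'$. Then \eqref{HK} and Minkowski's inequality give $\|U_sf\|_I\lesssim\|\tilde G\|_{V(L^2)}+o(1)$, the high frequencies being negligible as in Step 1. Finally, on $[0,s_0]$, the bound \eqref{smooth} and the convergence of Riemann sums give, uniformly,
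\[
\|\tilde u(s)\|_{L^4(\T^2_L)}^4=L^{-2}\sum_KN_s(\tilde a)\,\overline{\tilde a}\ \longrightarrow\ \|\tilde u^\infty(s)\|_{L^4(\R^2)}^4 .
\]
This proves \eqref{L4}.

\medskip\noindent\underline{Step 3: conclusion.}
By \eqref{L4}, we can split $I$ into intervals $J$ on which $\|\tilde u\|_J$ is small, and their number does not depend on $\eta$. We also have $\|a(0)-\tilde a(0)\|_2\le\eta+o(1)$. Apply \eqref{diff} and a continuity argument on each interval in turn. This gives $\sup_I\|a-\tilde a\|_2\le C\eta+o(1)$. By \eqref{smooth}, $\sup_I\|\tilde a-\Pi_L\tilde b\|_2\to0$. Hence
\[
\limsup_{L\to\infty}\,\sup_I\|a-\Pi_Lb\|_2\le C\eta,
\]
uniformly in $\lambda\in\cI$, and $\eta$ is arbitrary.\qed

\section{Proof of Proposition \ref{propS}: sharpness of the error}\label{sharp}

\noindent\underline{The term $\epsilon^2$.}
Since $E_0(g_0)(0)>0$, we can fix $s_0>0$ with $\int_0^{s_0}E_s(g_0)(0)\,ds\ne0$. The operators $N_s$ are uniformly bounded on $X^\sigma_L$, so at the time $s=s_0$,
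\[
a|_{K=0}=g_0(0)+i\kappa\int_0^{s_0}N_s(g_0)(0)\,ds+O(\epsilon^4).
\]
The integral converges to $\int_0^{s_0}E_s(g_0)(0)\,ds$ as $L\to\infty$. At the same time, $g(t/T^*,0)=g_0(0)+O(\epsilon^2/\ell)$. Hence $\operatorname{Err}(g_0,L)\gtrsim\epsilon^2$.

\medskip\noindent\underline{The term $1/\log L$.}
If $u$ solves \eqref{NLS} on $\T^2_L$ with data $g_0$, then $\frac12u(t/4,x/2)$ solves it on $\T^2_{2L}$ with data $\tilde g_0$. Its profile is $2a(t/4,2K)$. The solution of \eqref{CR} with data $\tilde g_0$ is $2g(\tau,2\xi)$. The time scale for the box of side $2L$ is $4\beta T^*$, where $\beta=\log L/\log2L$.

The same number $a(\beta T^*,0)$ is therefore approximated in two ways:
\[
|a(\beta T^*,0)-g(\beta,0)|\le\operatorname{Err}(g_0,L),\qquad|a(\beta T^*,0)-g(1,0)|\le\operatorname{Err}(\tilde g_0,2L).
\]
The Gaussian is a stationary wave of \eqref{CR}, that is, $g(\tau)=e^{\pm i\omega\tau}g_0$ \cite[Section 6]{FGH}. Here $\omega=\frac12\cE(g_0)(0)>0$. So $|g(1,0)-g(\beta,0)|\sim1-\beta\sim1/\log L$, which completes the proof.\qed

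\end{document}
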